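# Sharp decay to shock–rarefaction patterns for general systems of viscous conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $U_t+F(U)_x=U_{xx}$ for an arbitrary strictly hyperbolic $n\times n$ flux, without assuming an entropy. We prove that every weak superposition of rarefaction waves and Lax shocks is asymptotically stable, up to shifts of the shocks, under small perturbations in $L^2\cap L^\infty$. The perturbation is $o(t^{-\alpha(1-2/p)})$ in $L^p$ for all $2\le p\le\infty$, where $\alpha=1/3$ if all fields are genuinely nonlinear and $\alpha=1/4$ otherwise. If each field is genuinely nonlinear or linearly degenerate, this rate is optimal for every system and every such pattern.

## 1. Introduction

### 1.1. Setting

We study
$$U_t+F(U)_x=U_{xx},\qquad x\in\mathbb R,\quad U\in\mathbb R^n. \tag{1.1}$$
The flux is $C^7$ near a state $V_0$, and $DF$ has real eigenvalues $\lambda_1<\dots<\lambda_n$ there. The left and right eigenvectors satisfy $l_ir_j=\delta_{ij}$. The $k$-th field is *genuinely nonlinear* if $\nabla\lambda_k\cdot r_k\ne0$ at $V_0$, and we then normalize $\nabla\lambda_k\cdot r_k\equiv1$. It is *linearly degenerate* if $\nabla\lambda_k\cdot r_k\equiv0$.

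A *pattern* is a sequence of nearby states $V_0,\dots,V_n$ with the following property. For each $k$, either $V_{k-1}=V_k$, or the $k$-th field is genuinely nonlinear and $V_{k-1}$ is joined to $V_k$ by a $k$-rarefaction ($k\in\mathcal R$) or a Lax $k$-shock ($k\in\mathcal S$). Nothing is assumed about fields that carry no wave. Put
$$w_k^-=\lambda_k(V_{k-1}),\quad w_k^+=\lambda_k(V_k),\quad \delta_k=|w_k^+-w_k^-|,\quad \delta=\sum_k\delta_k,\quad \delta_*=\min_{k\in\mathcal S}\delta_k,$$
with $\delta_*=1$ if $\mathcal S=\emptyset$. The viscous waves are defined as follows.

* For $k\in\mathcal R$, let $U^k=\Gamma_k(w_k)$, where $\Gamma_k$ is the rarefaction curve parametrized by $\lambda_k$. The function $w_k$ solves $w_t+ww_x=w_{xx}$ with data $\sigma_k+\frac{\delta_k}2\tanh(\delta_kx)$, where $\sigma_k=\frac12(w_k^-+w_k^+)$. This is the profile used in [HHLX].
* For $k\in\mathcal S$, let $U^k=S_k(x-\sigma_kt-X_k(t))$. Here $\sigma_k$ is the shock speed, $S_k$ is the viscous profile with $\lambda_k(S_k(0))=\frac12(w_k^-+w_k^+)$, and $X_k$ is a shift with $X_k(0)=0$.

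Set
$$\bar U=V_0+\sum_{k\in\mathcal R\cup\mathcal S}(U^k-V_{k-1}),\qquad W=U-\bar U,\qquad A=\|W(0)\|_{2}+\|W(0)\|_\infty+\delta^{3/2}.$$

### 1.2. Previous results

For localized perturbations, the stability of weak shocks in general systems goes back to Goodman [Go], Liu [Li] and Szepessy–Xin [SX]. That of weak rarefactions is due to Szepessy–Zumbrun [SZ]. Without localization, the best results we know are the following.

* He, Huang, Liu and Xu [HHLX] treat (1.1) with **one rarefaction wave** and small $H^2$ perturbations. They prove stability and $\|W(t)\|_p=O(t^{-\frac12(\frac12-\frac1p)})$ for integers $3\le p<\infty$. Their constants and smallness thresholds depend on $p$.
* Kang, Vasseur and Wang [KVW] proved the stability of shock–rarefaction composites for the Navier–Stokes equations. For general systems with a convex entropy, Meng [Me] treats a $1$-shock combined with an $n$-shock or an $n$-rarefaction; see also Kwon, Meng and Vasseur [KMV]. These results are qualitative and concern the extremal families.
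* For the Navier–Stokes–Fourier system with $H^2$ data, Chen and Wang [CW] prove the sharp $L^\infty$ rate $o(t^{-1/4})$ for a single shock. Chen [Ch] obtains $O(t^{-1/12})$ on the whole line for a rarefaction–contact–shock composite.

### 1.3. New results

Let $\alpha=1/3$ if all $n$ fields are genuinely nonlinear, and $\alpha=1/4$ otherwise.

**Theorem 1.** There are $\varepsilon_0,C>0$, depending only on $F$ and $V_0$, such that the following holds for every pattern and all data with $A\le\varepsilon_0$.

**(a)** The solution is global, and there are $C^1$ shifts with $|\dot X_k(t)|\le C\|W(t)\|_\infty$ such that
$$\sup_{t\ge0}\|W(t)\|^2_{L^2\cap L^\infty}+\int_0^\infty\!\!\int\big(|W_x|^2+|\bar U_x||W|^2\big)\,dx\,dt+\sum_{k\in\mathcal S}\delta_k\int_0^\infty\dot X_k^2\,dt\le CA^2 .$$

**(b)** For every $2\le p\le\infty$,
$$\lim_{t\to\infty}t^{\alpha(1-2/p)}\|W(t)\|_p=0 .$$

**(c)** Suppose also that $A\le\varepsilon_0\sqrt{\delta_*}$, which is automatic if there are no shocks. Then for all $t\ge0$ and $2\le p\le\infty$,
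$$\|W(t)\|_p\le CA(1+t)^{-\frac12(\frac12-\frac1p)} .$$
If all fields are genuinely nonlinear, then also
$$\|W(t)\|_p\le CA^{\frac23+\frac2{3p}}(1+t)^{-\frac23(\frac12-\frac1p)} .$$

**Theorem 2 (optimality).** Suppose that all fields are genuinely nonlinear, or that some field is linearly degenerate. Fix any pattern with $\delta^{3/2}\le\varepsilon_0/2$ and any positive function $g(t)\to0$. Then there are data $W(0)$, arbitrarily small in $H^2$, and times $t_m\to\infty$ such that
$$t_m^{\alpha(1-2/p)}\|W(t_m)\|_p\,/\,g(t_m)\to\infty\qquad\text{for all }2\le p\le\infty .$$

Thus one rarefaction is replaced by any combination of shocks and rarefactions, including intermediate families. Parts (a) and (b) need no relation between the wave strengths and the size of the perturbation.

Even for a single rarefaction, Theorem 1 improves the decay theorem of [HHLX]:

* It reaches $p=\infty$, gives convergence in $L^2$, and uses one threshold and one constant for all $p$.
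* It needs no derivatives of the data.
* For genuinely nonlinear systems it gives a strictly larger exponent for every $p>2$.

We do not treat contact waves or other viscosity matrices, so our theorems do not contain those of [KVW, Me, KMV, CW, Ch].

**Methods and credit.** The energy estimate combines the interaction functional of Glimm and Bony [Gl, Bo], as used in [HHLX], with the shift and Poincaré inequality of [KV, KVW]. Related transversality estimates appear in [Go, BB].

The main new step is Proposition 7, an approximate maximum principle for the system. It measures sources in a norm attached to each characteristic family, in the spirit of Evans's adjoint method [Ev]. Bounding the solution at time $T$ by the dissipation after time $T/2$ is also the strategy of [CW]. The gain from genuine nonlinearity resembles the scalar interaction estimates of [GP].

**Notation.** We use the maximum norm on $\mathbb R^n$. For $Z=(z_j)$, the vector $\hat z_i$ is $Z$ with its $i$-th entry deleted. Constants $c,C$, and those implied by $O(\cdot)$, depend only on $F$ and $V_0$. Put $\lambda_i^0=\lambda_i(V_0)$ and fix $\theta\in(0,1]$ with $\lambda^0_{i+1}-\lambda_i^0\ge4\theta$. We freely use the comparison principle and interior $W^{2,1}_p$ estimates for $\partial_t+b\partial_x-\partial_x^2$ with bounded measurable $b$; see [LSU].

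## 2. The waves

For each wave put
$$w_k=\lambda_k(U^k),\qquad a_k=|\partial_xw_k|,\qquad \xi_k=x-\sigma_kt-X_k(t).$$
Let $\kappa_k=1$ on $\mathcal R$ and $\kappa_k=-1$ on $\mathcal S$. We set $X_k=0$ for $k\notin\mathcal S$, and $a_k=\kappa_k=0$ if there is no $k$-wave. Also put
$$a=\sum_ka_k,\qquad \nu(t)=\min\{\delta^2,1/t\},\qquad \Sigma_k=\{|x-\lambda_k^0t|\le\theta t\},$$
$$\bar w(\xi)=-\tfrac12\tanh(\xi/4),\qquad \bar a=-\bar w' .$$
Direct computation gives
$$\bar U_t+F(\bar U)_x-\bar U_{xx}=E-\sum_k\dot X_kU^k_x,$$
$$E=\sum_k\big(DF(\bar U)-DF(U^k)\big)U^k_x-\sum_{k\in\mathcal R}\Gamma_k''(w_k)a_k^2 .$$

**Lemma 3.** Suppose that $\delta\le\epsilon$ and $|\dot X_k|\le\epsilon$ on $[0,T]$, with $\epsilon$ small. Then the following hold on $[0,T]$. For every wave,
$$\int a_k\,dx=\delta_k,\quad a_k\le C\delta_k^2,\quad U_x^k=\kappa_ka_k\big(r_k(\bar U)+O(\delta)\big),\quad |U^k_{xx}|\le C\delta a_k, \tag{2.1}$$
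$$U_t^k=-\mu_kU_x^k,\qquad \partial_ta_k+\partial_x(\mu_ka_k)=0,\qquad\text{where }\mu_k=\lambda_k^0+O(\epsilon). \tag{2.2}$$
For $k\in\mathcal R$ we have $a_k\le1/t$. For $k\in\mathcal S$,
$$w_k-\sigma_k=\delta_k\big(\bar w(\delta_k\xi_k)+O(\delta)\big),\qquad a_k=\delta_k^2\big(\bar a(\delta_k\xi_k)+O(\delta e^{-\delta_k|\xi_k|/8})\big), \tag{2.3}$$
so that $a_k\le C\delta_k^2e^{-\delta_k|\xi_k|/8}$. Moreover, for $k\in\mathcal S$ and $f\in H^1$,
$$\int a_kf^2\le\frac1{\delta_k}\Big(\int a_kf\Big)^2+(1+C\delta)\int f_x^2 . \tag{2.4}$$
Finally, $|\bar U-U^k|\le C/t$ in $\Sigma_k$, and
$$|E|\le C\,\frac{a+\nu}{t},\qquad \int_0^T\|E\|_2\,dt\le C\delta^{3/2},\qquad\int_0^Tt\|E\|_2^2\,dt\le C\delta^3. \tag{2.5}$$
The bound $|E|\le C\delta^3$ holds for arbitrary shifts.

*Proof. Rarefactions.* We have $w_k=\sigma_k+\delta_kv(\delta_k^2t,\delta_k\xi_k)$, where $v(s,\xi)$ solves the viscous Burgers equation with data $\frac12\tanh\xi$. Put $q=v_\xi$ and $D=\partial_s+v\partial_\xi-\partial_\xi^2$. Then $Dv=0$, $Dq=-q^2$ and $Dq_\xi=-3qq_\xi$. Comparison gives
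$$0<q\le\frac1{s+2},\qquad |q_\xi|\le2q,\qquad q\le2e^{5s-2|\xi|},\qquad 0<\tfrac12\mp v\le e^{5s\mp2\xi}.$$
This proves (2.1), the bound $a_k\le1/t$, and (2.2) with $\mu_k=w_k-w_{k,xx}/w_{k,x}$.

*Shocks.* The profile lies on the one-dimensional center manifold of
$$S'=F(S)-F(V_{k-1})-\sigma_k(S-V_{k-1}),$$
which depends smoothly on the parameters $(V_{k-1},\sigma_k)$ near $(V_0,\lambda_k^0)$; see [MP]. Write this manifold as $S=\Gamma(w)$ with $w=\lambda_k(S)$. Then $w'=g(w)$, where
$$\Gamma'g=F(\Gamma)-F(V_{k-1})-\sigma_k(\Gamma-V_{k-1}).$$
At the base point, $\Gamma'=r_k$ and $g=g'=0$. Differentiating twice there gives $g''=l_kD^2F[r_k,r_k]=1$. Hence, along the profile, $\Gamma'=r_k+O(\delta)$, $g'=O(\delta)$ and
$$w'=\tfrac12(w-w_k^-)(w-w_k^+)(1+O(\delta)). \tag{2.6}$$
Integrating, $w(\xi)=\frac12(w_k^-+w_k^+)+\delta_k\bar w\big((1+O(\delta))\delta_k\xi\big)$. Since $\sigma_k=\frac12(w_k^-+w_k^+)+O(\delta_k^2)$, we obtain (2.1)–(2.3) with $\mu_k=\sigma_k+\dot X_k$.

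For a function on $[b,d]$ with mean $\bar f$,
$$\int_b^d(f-\bar f)^2=\frac1{d-b}\iint_{u<u'}\big(f(u')-f(u)\big)^2\le\frac12\int_b^d(w-b)(d-w)f'(w)^2\,dw,$$
because $(f(u')-f(u))^2\le(u'-u)\int_u^{u'}f'^2$. The substitution $w=w_k(x)$ and (2.6) give (2.4).

*The residual.* Outside $\Sigma_k$ we have $|\xi_k|\ge c(t+|x|)$. There $a_k\le C\delta_k^2e^{-c\delta_k(t+|x|)}$, and $U^k$ is within $C\delta_ke^{-c\delta_kt}$ of its end state on that side. Consequently, in $\Sigma_k$,
$$|\bar U-U^k|\le C\rho(t),\qquad \rho(t):=\sum_j\delta_je^{-c\delta_jt}\le C/t.$$
Outside $\Sigma_k$,
$$a_k|\bar U-U^k|\le C\delta\delta_k^2e^{-c\delta_k(t+|x|)}\le C\nu/t .$$
Since $|E|\le C\sum_ka_k|\bar U-U^k|+C\sum_{\mathcal R}a_k^2$, the pointwise bounds follow. We also get $\|E\|_2\le C\delta^{3/2}\rho+C\delta^{1/2}\nu^{3/2}$, which gives the two integral bounds. ∎

## 3. Stability and convergence in $L^2$

### 3.1. The equations

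From now on, eigenvalues and eigenvectors are evaluated at $\bar U$. Define
$$z_i=l_iW,\quad y_i=\partial_xz_i,\quad Z=(z_i),\quad Y=(y_i),\qquad \dot X_k=\frac1{\delta_k}\int a_kz_k\,dx\quad(k\in\mathcal S). \tag{3.1}$$
In particular $|\dot X_k|\le\|Z\|_\infty$.

Cut $F$ off outside a small ball about $V_0$; the estimates below keep $U$ in that ball. Then (1.1) has a unique global mild solution, bounded on bounded time intervals. The system for the shifts is a Lipschitz ODE, so it too has a global solution. By standard parabolic theory,
$$W\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)\cap C((0,\infty);H^3),$$
and
$$W_t+\big(F(\bar U+W)-F(\bar U)\big)_x-W_{xx}=\sum_k\dot X_kU^k_x-E .$$
Duhamel's formula and the singular Gronwall inequality give, for $0\le s<t\le s+1$,
$$\|W(t)\|_\infty\le C\min\big\{\|W(s)\|_\infty,\,(t-s)^{-1/4}\|W(s)\|_2\big\}+C\sup_{[s,t]}\|E\|_\infty. \tag{3.2}$$

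We work on an interval $[0,T]$ on which
$$\delta+\|Z(t)\|_2+\|Z(t)\|_\infty\le\epsilon, \tag{3.3}$$
with $\epsilon$ small. Let $L_i=\partial_t+\lambda_i\partial_x-\partial_x^2$ and $\gamma^i_{jk}=l_iD^2F(\bar U)[r_j,r_k]$. Note that $\gamma^i_{ii}=\nabla\lambda_i\cdot r_i$. We claim that
$$G_i:=L_iz_i=-\sum_{j,k}\gamma^i_{jk}z_jy_k-\kappa_ia_iz_i-a_i\dot X_i+R_i, \tag{3.4}$$
where
$$|R_i|\le C\Big(\sum_ka_k|\hat z_k|+\epsilon\sum_ka_k(|Z|+|\dot X_k|)+(a+|Z|^2)|Y|+|E|\Big). \tag{3.5}$$

To see this, write the flux term as
$$(DF(\bar U)W)_x+D^2F(\bar U)[W,W_x]+O(|W|^2|W_x|+a|W|^2).$$
Substitute $W=\sum z_jr_j$ and multiply by $l_i$. Derivatives of the frame contribute $z_jL_jr_j-2y_j\partial_xr_j$. By (2.1) and (2.2),
$$L_jr_j=\sum_k(\lambda_j-\mu_k)Dr_j\,U_x^k+O(\delta a)=O\Big(\sum_{k\ne j}a_k+\epsilon a\Big).$$
Finally,
$$\partial_x\lambda_i=\kappa_ia_i+O\Big(\delta a_i+\sum_{k\ne i}a_k\Big),\qquad l_iU_x^k=\kappa_ka_k(\delta_{ik}+O(\delta)).$$
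These relations give (3.4) and (3.5).

### 3.2. Approximate entropies

Put $\Pi=\sum_{j<k}|z_jz_k|$ and
$$\mathfrak d=|Y|^2+\sum_ka_k(|Z|^2+\dot X_k^2),$$
$$\mathfrak r=|Z|\sum_ka_k|\hat z_k|+(\Pi+|Z|^3)|Y|+|Z||E|+\epsilon\mathfrak d,\qquad \mathfrak h=\mathfrak d+\mathfrak r .$$

**Lemma 4.** Let $\Phi$ be $C^1$ and piecewise $C^2$, with $\Phi(0)=\Phi'(0)=0$ and $|\Phi''|\le1$. Evaluate $\Phi$ and its derivatives at $z_i$, and put
$$Q=\lambda_i\Phi+\gamma^i_{ii}\int_0^{z_i}s\Phi'(s)\,ds+\sum_{j\ne i}\gamma^i_{ij}\,z_i\Phi'\,z_j .$$
Then, uniformly in $\Phi$,
$$\partial_t\Phi+\partial_xQ-\partial_x^2\Phi=-\Phi''y_i^2+\kappa_ia_i(\Phi-z_i\Phi')-a_i\dot X_i\Phi'+O(\mathfrak r)=O(\mathfrak h). \tag{3.6}$$

*Proof.* Multiply (3.4) by $\Phi'$, and use $|\Phi'|\le|z_i|$ and the formula for $\partial_x\lambda_i$. Only the terms $\gamma^i_{jk}\Phi'z_jy_k$ need comment.

If $j\ne i$, such a term is $O(\Pi|Y|)$. If $j=k=i$, it equals $\gamma^i_{ii}\partial_x\int_0^{z_i}s\Phi'(s)\,ds$. If $j=i\ne k$, we use
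$$z_i\Phi'y_k=\partial_x(z_i\Phi'z_k)+O(|z_iz_k||y_i|).$$
Moving $\gamma^i_{jk}$ inside the derivative costs $O(a|Z|^3)=O(\epsilon\mathfrak d)$. ∎

We use the interaction functional in the following form.

**Lemma 5.** Suppose $e_t+f_x=h$ and $\tilde e_t+\tilde f_x=\tilde h$ on $[0,T]\times\mathbb R$, with fluxes vanishing at $x=\pm\infty$. Put $\|e\|_*=\sup_t\|e(t)\|_1$. Then
$$\Big|\iint(f\tilde e-\tilde fe)\Big|\le2\|e\|_*\|\tilde e\|_*+\|e\|_*\|\tilde h\|_{L^1}+\|\tilde e\|_*\|h\|_{L^1}.$$

*Proof.* Differentiate $\iint_{x<x'}e(t,x)\tilde e(t,x')\,dx\,dx'$ in time, and integrate over $[0,T]$. ∎

### 3.3. Proof of Theorem 1(a)

On $[0,T]$ put
$$N^2=\sup_t\|Z\|_2^2+\iint\mathfrak d,\qquad N_1^2=\iint\sum_ka_k|\hat z_k|^2,\qquad N_2^2=\iint\Pi^2 .$$
We have $\int|Z|^6\le C\|Z\|_2^4\|Y\|_2^2$. With (2.5), this gives
$$\iint\mathfrak r\le CN\big(N_1+N_2+\delta^{3/2}+\epsilon N\big),\qquad \iint\mathfrak h\le CH,\quad H:=N^2+N_2^2+\delta^3 .$$

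Integrate (3.6) with $\Phi(z)=z^2/2$. For $i\notin\mathcal S$ the dissipation is $\int y_i^2+\frac12\int a_iz_i^2$. For $i\in\mathcal S$, by (3.1) and (2.4), it is
$$\int y_i^2-\frac12\int a_iz_i^2+\delta_i\dot X_i^2\ge\frac15\Big(\int y_i^2+\int a_iz_i^2+\delta_i\dot X_i^2\Big).$$
Hence $N^2\le C(A^2+N_1^2+\iint\mathfrak r)$, and so
$$N\le C(A+N_1+N_2). \tag{3.7}$$

By (3.6), the density $e=z_j^2/2$ has flux $(\lambda_j^0+O(\epsilon))e-z_jy_j$ and source $O(\mathfrak h)$. For $k\ne j$, apply Lemma 5 first with $\tilde e=a_k$, using (2.2), and then with $\tilde e=z_k^2/2$. Since the speeds are separated,
$$N_1^2\le C\delta H+C\iint a|Z||Y|\le C\epsilon H,$$
$$N_2^2\le C\epsilon^2H+C\iint\Pi|Z||Y|\le C\epsilon H .$$
Thus $N_1^2+N_2^2\le C\epsilon(N^2+\delta^3)$. For small $\epsilon$, (3.7) and then (3.2) give
$$N^2+N_2^2+\iint\mathfrak h+\sup_t\|Z\|_\infty^2\le CA^2 . \tag{3.8}$$

The function $\|Z(t)\|_2$ is continuous, and (3.2) bounds $\|Z(t)\|_\infty$ by $C(A+\sup_{s\le t}\|Z(s)\|_2)$. A continuity argument therefore gives (3.3) and (3.8) on $[0,\infty)$, with $\epsilon\le CA^{2/3}$. This proves (a). ∎

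### 3.4. Convergence to zero

By (3.8), $\|Z\|_\infty^4\le C\|Z\|_2^2\|Y\|_2^2$ is integrable in time. Hence $\inf_{(t-1,t)}\|Z\|_\infty\to0$, and (3.2) and (2.5) give $\|Z(t)\|_\infty\to0$.

Now let $\Phi_\rho(z)=z^2/2$ for $|z|\le\rho$, and $\Phi_\rho(z)=\rho|z|-\rho^2/2$ otherwise. For large $t$ we have $\Phi_\rho(z_i(t))=z_i(t)^2/2$. So (3.6) gives, for every $s$,
$$\limsup_{t\to\infty}\tfrac12\|z_i(t)\|_2^2\le\int\Phi_\rho(z_i(s))\,dx+C\int_s^\infty\!\!\int\mathfrak h .$$
Let $\rho\to0$, using dominated convergence, and then let $s\to\infty$. We obtain
$$\|Z(t)\|_2+\|Z(t)\|_\infty\to0 . \tag{3.9}$$

## 4. An approximate maximum principle

The first lemma handles the shock layers.

**Lemma 6.** Given $C_0$, the following holds for all sufficiently small $\eta>0$. Let $\psi(s,\xi)$ be continuous and locally $W^{2,1}_p$, for all finite $p$, on $[-\frac1{2\eta},0]\times\mathbb R$. Suppose that $|\psi|\le C_0(e^{-|\xi|/8}+\eta)$ and
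$$\Big|\psi_s+(\bar w\psi)_\xi-\psi_{\xi\xi}+\bar a\int\bar a\psi\,d\xi\Big|\le C_0\eta\,(1+|\psi_\xi|)\qquad\text{for }|\xi|<1/\eta .$$
Then $\|\psi(0,\cdot)\|_\infty\le1/4$.

*Proof.* Otherwise there are $\eta_m\to0$ and functions $\psi_m$ with $|\psi_m(0,\cdot)|>1/4$ at some point. These points stay bounded. By interior estimates, a subsequence converges locally uniformly on $(-\infty,0]\times\mathbb R$ to a solution of
$$\psi_s+(\bar w\psi)_\xi-\psi_{\xi\xi}+\bar a\int\bar a\psi=0,\qquad|\psi|\le C_0e^{-|\xi|/8},\qquad\psi(0,\cdot)\not\equiv0 .$$
Interior estimates also give exponential decay of $\psi_\xi$.

The proof of (2.4) gives $\int\bar a\psi^2\le(\int\bar a\psi)^2+\int\psi_\xi^2$. Combining this with Nash's inequality $\|\psi\|_2^6\le C\|\psi\|_1^4\|\psi_\xi\|_2^2$, we get
$$\frac d{ds}\|\psi\|_2^2=\int\bar a\psi^2-2\int\psi_\xi^2-2\Big(\int\bar a\psi\Big)^2\le-\|\psi_\xi\|_2^2\le-cC_0^{-4}\|\psi\|_2^6 .$$
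Thus $\|\psi(0)\|_2^4\le CC_0^4/|s|$ for every $s<0$. So $\psi(0,\cdot)=0$, a contradiction. ∎

Define
$$B(T)^2=\sup_{t\ge T/2}\big(\|Z\|_2^2+\|Z\|_\infty^2\big)+\int_{T/2}^\infty\!\int\big(\mathfrak h+t|E|^2\big)\,dx\,dt+\nu(T)^2 .$$
By (2.5), (3.8) and (3.9), we have $B(T)\le CA$ and $B(T)\to0$. Put
$$\mathfrak m(B,T)=\begin{cases}BT^{-1/4},&\alpha=1/4,\\ \min\{BT^{-1/4},\,B^{2/3}T^{-1/3}\},&\alpha=1/3.\end{cases}$$

**Proposition 7.** There is a small $\eta>0$ such that the following holds when $\varepsilon_0$ is small enough. Let $T\ge4\eta^{-2}$, and let $B$ and $M>0$ satisfy:

1. $B(T)\le B\le\eta\sqrt{\delta_*}$;
2. $\sup_{[T/2,T]}\|Z\|_\infty\le M\le\eta$, and $M\le\eta\delta_k$ for each $k\in\mathcal S$ with $\delta_k^2T\ge1$;
3. $M\ge\eta^{-2n-2}\big(\mathfrak m(B,T)+\nu(T)\big)$.

Then $\|Z(T)\|_\infty\le M/2$.

*Proof.* All constants $C$ below are independent of $\eta$. We take $\varepsilon_0$ so small that $\epsilon\le\eta$ in (3.3). Write $\nu=\nu(T)$. Hypothesis 3 gives $\nu\le\eta M$ and $BT^{-1/2}\le M$.

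Consider the $n+1$ numbers $\tau=\eta T,\eta^3T,\dots,\eta^{2n+1}T$. For each $k$, at most one of them satisfies $\eta<\delta_k^2\tau<1/\eta$. We can therefore fix one for which every shock is either *young*, meaning $\delta_k^2\tau\le\eta$, or *old*, meaning $\delta_k^2\tau\ge1/\eta$. For old shocks,
$$M\le\eta\delta_k,\qquad 1/T\le\eta\delta_k . \tag{4.1}$$
Put $J=[T/2,T]$, $t_0=T-\tau$ and $I=[t_0,T]$. On $J\times\mathbb R$ define the Lipschitz weight
$$\omega=\min\Big\{M^{-2},\ t-T/2,\ \min_{k\in\mathcal S}\big(\delta_k^{-2}+|\xi_k|\big)\Big\}.$$
By its definition and Lemma 3,
$$|\omega_t|\le C,\quad|\omega_x|\le\min\{1,\sqrt\omega\},\quad\omega a\le C\min\{1,\delta^2T\}=CT\nu,\quad\omega|E|\le C\nu . \tag{4.2}$$
Also $\omega\ge\eta^{-2}$ on $I\times\mathbb R$. From (3.4) and (4.2),
$$|G|\le C\Big((|Z|+a)|Y|+\sum_ka_k(|Z|+|\dot X_k|)+|E|\Big),\qquad \omega|G|^2\le C\big(\mathfrak d+\omega|E|^2\big). \tag{4.3}$$

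**Step 1. A pointwise gradient bound.** We show that
$$\Theta:=\sup_{J\times\mathbb R}\sqrt\omega\,|Y|\le CM . \tag{4.4}$$
The quantity $\Theta$ is finite, and $\omega|G|\le C(\Theta+M)$ by (4.2) and (4.3).

Fix a point $(t_1,x_1)$ with $\omega_1=\omega(t_1,x_1)>0$. Let $\ell=\rho\sqrt{\omega_1}$, where $\rho$ is a small constant. Let $x(t)$ solve $\dot x=\lambda_j(\bar U(t,x))$ with $x(t_1)=x_1$. On the cylinder
$$t_1-\ell^2\le t\le t_1,\qquad|x-x(t)|\le\ell,$$
the first two bounds in (4.2) give $\omega\ge\omega_1/4$. In the frame moving with $x(t)$, the drift of $L_j$ on this cylinder is at most $C\ell\sup a\le1/\ell$.

The rescaled interior gradient estimate gives $|y_j(t_1,x_1)|\le C(M/\ell+\ell\sup|G|)$, with the supremum taken over the cylinder. Hence $\Theta\le CM/\rho+C\rho(\Theta+M)$. Choosing $\rho$ small proves (4.4). In particular,
$$|Y|\le C\eta M\quad\text{on }I\times\mathbb R. \tag{4.5}$$

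**Step 2. A weighted derivative energy.** Fix $j$, and put $q=\partial_xy_j+G_j$ and $e=\omega y_j^2/2$. Then $\partial_ty_j+\partial_x(\lambda_jy_j)=q_x$, and therefore
$$e_t+(\lambda_je-\omega y_jq)_x=h, \tag{4.6}$$
where
$$h=-\omega q^2+\omega G_jq-\omega_xy_jq+\tfrac12(\omega_t+\lambda_j\omega_x-\omega\,\partial_x\lambda_j)y_j^2 .$$
By (4.2),
$$|h+\omega q^2|\le\tfrac12\omega q^2+C(y_j^2+\omega G_j^2).$$
Since $e=0$ at $t=T/2$, integration and (4.3) give
$$\sup_J\int e\,dx+\iint_{J\times\mathbb R}\big(\omega|\partial_xy_j|^2+|h|\big)\le CB^2 . \tag{4.7}$$
As $\omega\ge1$ on $I$ and $\|f\|_\infty^2\le2\|f\|_2\|f_x\|_2$, it follows that
$$\int_I\|Y\|_\infty^2\,dt\le CB^2,\qquad\int_I\|Z\|_\infty^4\,dt\le CB^4 . \tag{4.8}$$

**Step 3. Reduction to scalar equations.** From now on $t\in I$. Define
$$u_i=z_i+\sum_{j\ne i}\frac{\gamma^i_{ij}}{\lambda_i-\lambda_j}\,z_iz_j,\qquad \zeta_i=|\hat z_i|+|Z|^2+|Y|\le CM .$$
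Since $L_iz_j=G_j+(\lambda_i-\lambda_j)y_j$,
$$L_i(z_iz_j)=(\lambda_i-\lambda_j)z_iy_j+z_iG_j+z_jG_i-2y_iy_j .$$
So the correction in $u_i$ cancels the terms $\gamma^i_{ij}z_iy_j$ with $j\ne i$ in (3.4). By (3.5), (4.3) and (4.5),
$$L_iu_i+\gamma^i_{ii}z_iy_i+\kappa_ia_iz_i+a_i\dot X_i=O\Big(\zeta_i|Y|+a_i|\hat z_i|+M\sum_{k\ne i}a_k+\eta Ma+|E|\Big).$$

Next, $\partial_xu_i-y_i=O(|Z||Y|+a|Z|^2)$. This lets us replace $z_iy_i$ by $z_i\partial_xu_i$ on the left. It also gives $|Y|\le C(|\partial_xu_i|+|\hat y_i|+a|Z|^2)$.

We split the error pointwise, in proportion to the terms that bound it. The part bounded by $C\zeta_i|\partial_xu_i|$ is moved into the drift. This gives
$$\mathcal P_iu_i=a_i\chi_i+H_i,\qquad\mathcal P_i=\partial_t+b_i\partial_x-\partial_x^2, \tag{4.9}$$
with bounded measurable functions satisfying
$$b_i=\lambda_i+\gamma^i_{ii}z_i+O(\zeta_i),\qquad\chi_i=-\kappa_iz_i-\dot X_i+O(|\hat z_i|),$$
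$$|H_i|\le C\Big(\zeta_i|\hat y_i|+M\sum_{k\ne i}a_k+\eta Ma+|E|\Big).$$

For bounded $f$, let $\mathcal G_if$ be the bounded solution of $\mathcal P_i\Psi=f$ on $I\times\mathbb R$ with $\Psi(t_0)=0$. Define
$$[f]_i=\big\|\mathcal G_i|f|\big\|_{L^\infty(I\times\mathbb R)} .$$
The operator $\mathcal G_i$ is linear and positive, so Hölder's inequality holds for $[\cdot]_i$. Comparison gives $[f]_i\le\int_I\|f\|_\infty dt$. It also gives, for bounded $\Psi$,
$$f\ge0,\quad\mathcal P_i\Psi\ge f-g\qquad\Longrightarrow\qquad[f]_i\le2\|\Psi\|_\infty+[g]_i . \tag{4.10}$$

**Step 4. Sources carried by a shock.** Let $k\in\mathcal S$, and let $f\ge0$ be even, bounded and integrable. We claim that
$$[f(\xi_k)]_i\le C\|f\|_1\qquad\text{if }i\ne k, \tag{4.11}$$
and that, if $k$ is old,
$$[f(\xi_k)]_k\le C\delta_k^{-1}\|f\|_1\qquad\text{if }\operatorname{supp}f\subset[-\theta T/8,\theta T/8], \tag{4.12}$$
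$$\mathcal G_k\big(e^{-\delta_k|\xi_k|/8}\big)\le C\delta_k^{-2}\big(e^{-\delta_k|\xi_k|/8}+\eta\big). \tag{4.13}$$

Put $\beta=b_i-\sigma_k-\dot X_k$, so that $\mathcal P_i\,g(\xi_k)=\beta g'-g''$.

If $i\ne k$, then $\beta$ has a fixed sign and $|\beta|\ge\theta$. By symmetry suppose $\beta\ge\theta$. Take $g(-\infty)=0$ and $g'(\xi)=\int_\xi^\infty e^{-\theta(s-\xi)}f(s)\,ds$. Then $\beta g'-g''\ge f$ and $\|g\|_\infty=\|f\|_1/\theta$. This proves (4.11).

Now let $i=k$ be old. The region $|\xi_k|\le\theta T/4$ lies in $\Sigma_k$. There, Lemma 3 and (4.1) give
$$\beta=\delta_k\big(\bar w(\delta_k\xi_k)+O(\eta)\big). \tag{4.14}$$
In that region we thus have $-\beta\operatorname{sgn}\xi_k\ge m(|\xi_k|)$, where $m=-\delta_k$ on $[0,4/\delta_k)$ and $m=\delta_k/4$ on $[4/\delta_k,\infty)$.

Solve $\varphi'+m\varphi=f$ on $[0,\infty)$ with $\varphi(0)=0$, and put $g(\xi)=\int_{|\xi|}^\infty\varphi$. Then
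$$0\le\varphi(\xi)\le C\int_0^\xi e^{-\delta_k(\xi-s)/4}f(s)\,ds .$$
We have $\mathcal P_k\,g(\xi_k)\ge f$ for $|\xi_k|\le\theta T/4$, and $\mathcal P_k\,g(\xi_k)\ge f-C\varphi(|\xi_k|)$ elsewhere. By comparison,
$$\mathcal G_k\big(f(\xi_k)\big)\le g(\xi_k)+CT\sup_{\xi\ge\theta T/4}\varphi(\xi).$$
In the case of (4.12), both terms are at most $C\delta_k^{-1}\|f\|_1$. For (4.13), use $\varphi\le C\delta_k^{-1}e^{-\delta_k\xi/8}$ and $\delta_kTe^{-c\delta_kT}\le C\eta$. The claims are proved.

For a rarefaction or a young shock, $\tau\sup_I\|a_k\|_\infty\le C\eta$. Together with (4.11) and (4.13), this gives
$$[a_k]_i\le C\eta\quad\text{unless $i=k$ is an old shock},\qquad [a]_i\le C\min\{1,\delta^2T\}. \tag{4.15}$$
By (2.5), it follows that $[E]_i\le C\nu$.

**Step 5. Transversal components.** Let $j\ne i$, and put $\Psi=\int_{-\infty}^xz_j^2/2$. By Lemma 4,
$$\mathcal P_i\Psi=\tfrac12\big(\lambda_i^0-\lambda_j^0+O(\eta)\big)z_j^2+O(\|\mathfrak h(t)\|_1).$$
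Applying (4.10) to $\pm\Psi$ gives $[z_j^2]_i\le CB^2$. With (4.8), we obtain
$$[\zeta_i^2]_i\le CB^2 . \tag{4.16}$$

Next put $\Psi=\int_{-\infty}^xe$, with $e=\omega y_j^2/2$ as in Step 2. By (4.6),
$$\mathcal P_i\Psi=(b_i-\lambda_j)e+\omega y_jG_j-\tfrac12\omega_xy_j^2+\int_{-\infty}^xh .$$
Here $|\omega_x|\le\eta^2\omega$. Young's inequality, (4.7) and (4.10) give $[\omega y_j^2]_i\le CB^2+C[\omega|G|^2]_i$. By (4.2), (4.3), (4.8), (4.15) and $\|Z\|_\infty\le B$,
$$[\omega|G|^2]_i\le C\big([|Y|^2]_i+B^2[a]_i+\nu[E]_i\big)\le CB^2 .$$
Therefore
$$[\omega|\hat y_i|^2]_i\le CB^2 . \tag{4.17}$$

**Step 6. The source $H_i$ is small.** Let $\omega_*=\min\{\eta^2\delta_*^2M^{-2},\,\theta T/8\}$. By (4.16), (4.17), hypothesis 1 and $BT^{-1/2}\le M$,
$$\big[\zeta_i|\hat y_i|\mathbf 1_{\omega\ge\omega_*}\big]_i\le CB^2\omega_*^{-1/2}\le C\Big(\frac{B^2M}{\eta\delta_*}+B^2T^{-1/2}\Big)\le C\eta M .$$

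Where $\omega<\omega_*$, the minimum defining $\omega$ is attained at a shock. So (4.4) gives, at such points,
$$\zeta_i|\hat y_i|\le CM^2\sum_{k\in\mathcal S}f_k(\xi_k),\qquad f_k(\xi)=(\delta_k^{-2}+|\xi|)^{-1/2}\,\mathbf 1_{\delta_k^{-2}+|\xi|<\omega_*}.$$
We have $\|f_k\|_1\le4\sqrt{\omega_*}$. If $i\ne k$ or $k$ is old, (4.11) and (4.12) give $[f_k(\xi_k)]_i\le C\sqrt{\omega_*}/\delta_*$. If $k$ is young and $f_k\not\equiv0$, then $[f_k(\xi_k)]_i\le\delta_k\tau\le\delta_k^{-1}\le\sqrt{\omega_*}$.

This region therefore contributes at most $CM^2\sqrt{\omega_*}/\delta_*\le C\eta M$. Using (4.15) and $[E]_i\le C\nu$ for the other terms of $H_i$, we conclude that
$$[H_i]_i\le C\eta M . \tag{4.18}$$

**Step 7. Averaging.** By (4.8) and Hölder's inequality, $[z_i]_i\le CB\tau^{3/4}$.

If the $i$-th field is genuinely nonlinear, there is a second bound. Apply Lemma 4 to the nonconvex function $\Phi(z)=z|z|/2$, and put $\Psi=\int_{-\infty}^x\Phi(z_i)$. Since $\gamma^i_{ii}=1$,
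$$\mathcal P_i\Psi=b_i\Phi-Q+O(\|\mathfrak h(t)\|_1)=\Big(\frac12-\frac13\Big)|z_i|^3+O\big(\zeta_iz_i^2+\|\mathfrak h(t)\|_1\big).$$
As $z_i^2\le\zeta_i$, (4.10) and (4.16) give $[|z_i|^3]_i\le CB^2$. Hence $[z_i]_i\le CB^{2/3}\tau^{2/3}$.

For either value of $\alpha$, hypothesis 3 and $\tau\ge\eta^{2n+1}T$ now give
$$[u_i]_i\le2[z_i]_i\le C\tau\,\mathfrak m(B,\tau)\le C\eta\tau M . \tag{4.19}$$

Put $\phi_i=\mathcal G_i(a_i\chi_i)$. Since $|\chi_i|\le CM$, (4.13) and (4.15) give
$$|\phi_i|\le CM\big(e^{-\delta_i|\xi_i|/8}+\eta\big)\ \text{ if $i$ is an old shock},\qquad|\phi_i|\le C\eta M\ \text{ otherwise}. \tag{4.20}$$
In both cases $[\phi_i]_i\le C\eta\tau M$. For old shocks this follows from (4.13) and $\delta_i^{-2}\le\eta\tau$.

The function $v_i=u_i-\phi_i$ satisfies $\mathcal P_i\big((t-t_0)v_i\big)=v_i+(t-t_0)H_i$. By (4.18) and (4.19),
$$(t-t_0)|v_i|\le[v_i]_i+\tau[H_i]_i\le C\eta\tau M .$$
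Since $|u_i-z_i|\le CM^2\le C\eta M$, we obtain
$$z_i=\phi_i+O(\eta M)\qquad\text{on }[T-\tau/2,T]\times\mathbb R. \tag{4.21}$$
In particular, $\|z_i(T)\|_\infty\le C\eta M$ unless $i$ is an old shock.

**Step 8. Old shocks.** Let $k$ be old. Consider the region $t\in[T-\tau/2,T]$, $|\xi_k|\le\theta T/4$. Every other shock $j$ has $|\xi_j|\ge cT$ there. By (4.1), (4.20) and (4.21), we have $|\hat z_k|\le C\eta M$ in this region. Using (3.1) and (4.21), we get there
$$\chi_k=\phi_k-\frac1{\delta_k}\int a_k\phi_k\,dx+O(\eta M).$$

Regard $\psi=\phi_k/M$ as a function of $s=\delta_k^2(t-T)$ and $\xi=\delta_k\xi_k$. Since $\delta_k^2\tau\ge1/\eta$ and $\tau\le\eta T$, the region contains $-\frac1{2\eta}\le s\le0$, $|\xi|\le1/\eta$.

The equation $\mathcal P_k\phi_k=a_k\chi_k$, together with (2.3), (4.14) and (4.20), shows that $\psi$ satisfies the hypotheses of Lemma 6, with $C_0$ independent of $\eta$. Hence $\|\phi_k(T)\|_\infty\le M/4$ for small $\eta$.

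By (4.21), $\|Z(T)\|_\infty\le(\frac14+C\eta)M\le M/2$ once $\eta$ is fixed small enough. ∎

## 5. Proof of Theorem 1(b) and (c)

We have $\|W\|_p\le\|W\|_2^{2/p}\|W\|_\infty^{1-2/p}$. By (3.8) and (3.9), it suffices to treat $p=\infty$.

**Part (b).** Fix $\rho>0$ and put $f(t)=t^\alpha\|Z(t)\|_\infty$. Take
$$B=B(T),\qquad M=\max\Big\{\sup_{[T/2,T]}\|Z\|_\infty,\ \rho T^{-\alpha}\Big\}.$$
As $T\to\infty$ we have $B\to0$, $M\to0$ and $\mathfrak m(B,T)+\nu(T)=o(T^{-\alpha})$. So Proposition 7 applies for all large $T$, and it gives
$$f(T)\le\max\Big\{2^{\alpha-1}\sup_{[T/2,T]}f,\ \rho\Big\}.$$
Since $2^{\alpha-1}<1$, this shows first that $f$ is bounded, and then that $\limsup f\le\rho$. As $\rho$ is arbitrary, (b) follows.

**Part (c).** We may assume $A>0$. Take $B=C_1A$, with $C_1\ge1$ so large that $B$ bounds $B(T)$ and $\|Z(T)\|_\infty$ for all $T$. For small $\varepsilon_0$, hypothesis 1 holds. Moreover,
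$$\nu(T)\le\min\{\delta^{3/2}T^{-1/4},\,\delta^{4/3}T^{-1/3}\}\le\mathfrak m(B,T).$$

Let $K=2\eta^{-2n-2}$. We claim that $\|Z(t)\|_\infty<K\mathfrak m(B,t)$ for all $t>0$. For $t\le4\eta^{-2}$ this follows from $\|Z\|_\infty\le B$. If the claim fails, let $T>4\eta^{-2}$ be the first time of equality, and put
$$M=K\mathfrak m(B,T/2)\le2KBT^{-1/4}.$$
Hypothesis 3 holds. So does hypothesis 2, for small $\varepsilon_0$. Indeed $M\le\eta$, and if $k\in\mathcal S$ has $\delta_k^2T\ge1$, then
$$M\le2KC_1\varepsilon_0\sqrt{\delta_*\delta_k}\le\eta\delta_k .$$
Proposition 7 gives $\|Z(T)\|_\infty\le M/2\le2^{-2/3}K\mathfrak m(B,T)$, a contradiction. The claim and the bound $\|Z\|_\infty\le B$ prove (c). ∎

## 6. Proof of Theorem 2

If $\alpha=1/4$, let $i$ be a linearly degenerate field. If $\alpha=1/3$, let $i$ be any field. Let $\lambda,l,r$ denote $\lambda_i,l_i,r_i$ at the right end state $V_n$.

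Fix $\varphi\in C_c^\infty(-1,1)$ with $\|\varphi\|_2=1$, and a small $\rho>0$. For $m\ge1$ put $\rho_m=2^{-m}\rho$, and choose $t_m\ge m$ with $g(t_m)\le\rho_m^4$. Define
$$\ell_m=\rho_m^{-4}t_m^{2\alpha},\qquad\varphi_m(t,x)=\ell_m^{-1/2}\varphi\Big(\frac{x-x_m-\lambda t}{\ell_m}\Big),\qquad W(0)=\sum_m\rho_m\varphi_m(0,\cdot)\,r .$$
The points $x_m$ will be chosen large, and such that the supports are disjoint. Then $\|W(0)\|_{H^2}\le C\rho$, so Theorem 1 applies.

Let $\mathcal T_m=\{0\le t\le t_m,\ |x-x_m-\lambda t|\le\ell_m\}$. As $x_m\to\infty$, $\bar U\to V_n$ uniformly on $\mathcal T_m$. This convergence is uniform over all data covered by Theorem 1, because $|\dot X_k|\le1$. Below, $o(1)$ denotes a quantity tending to zero in this uniform sense, with $m$ fixed.

Put
$$\Lambda_m(t)=\int\varphi_m\,l\,(U-V_n)\,dx,\qquad\mathcal N=l\big(F(U)-F(V_n)-DF(V_n)(U-V_n)\big).$$
By (1.1), $\Lambda_m'=\int\partial_x\varphi_m\,\mathcal N+\int\partial_x^2\varphi_m\,l\,(U-V_n)$. Since $\Lambda_m(0)=\rho_m+o(1)$,
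$$|\Lambda_m(t_m)-\rho_m|\le C\ell_m^{-3/2}\iint_{\mathcal T_m}|\mathcal N|+Ct_m\ell_m^{-2}+o(1). \tag{6.1}$$

*Case $\alpha=1/3$.* On $\mathcal T_m$ we have $|\mathcal N|\le C|Z|^2+o(1)$. By (3.8), the right side of (6.1) is at most $Ct_m\ell_m^{-3/2}+o(1)\le C\rho_m^2+o(1)$.

*Case $\alpha=1/4$.* Here $lD^2F(V_n)[r,r]=0$, so on $\mathcal T_m$
$$|\mathcal N|\le C\big(\Pi+|Z|^3+|\hat z_i|^2\big)+o(1).$$
By §3.3, $\Pi+|Z|^3$ is bounded in $L^2((0,\infty)\times\mathbb R)$. Its integral over $\mathcal T_m$ is therefore at most $C(\ell_mt_m)^{1/2}$.

For $j\ne i$, apply Lemma 5 with $e=z_j^2/2$. Take for $\tilde e$ a cutoff moving with speed $\lambda$, with $0\le\tilde e\le1$, $\tilde e=1$ on $\mathcal T_m$ and $\int\tilde e\,dx\le4\ell_m$. This gives
$$\iint\tilde ez_j^2\le C\ell_m+C\iint\tilde e|z_jy_j|,$$
and so $\iint_{\mathcal T_m}z_j^2\le C\ell_m$ by Young's inequality and (3.8). The right side of (6.1) is thus at most
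$$C\big(t_m^{1/2}\ell_m^{-1}+\ell_m^{-1/2}+t_m\ell_m^{-2}\big)+o(1)\le C\rho_m^2+o(1).$$

In both cases, take $\rho$ small and choose the points $x_m$ successively, each large enough. Hölder's inequality then gives
$$\frac{\rho_m}2\le\Big|\int\varphi_m(t_m)\,l\,W(t_m)\,dx\Big|\le C\ell_m^{\frac12-\frac1p}\|W(t_m)\|_p .$$
Hence
$$t_m^{\alpha(1-2/p)}\|W(t_m)\|_p\ge c\rho_m^3\ge c\,g(t_m)/\rho_m .$$
Since $\rho_m\to0$, the theorem follows. ∎
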